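# Many copies for the price of one: multi-party communication has no direct sum theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a total Boolean function for five players whose randomized communication complexity is Θ(n), although any m copies can be computed together with O(n+m) bits. The same holds for public information complexity, which answers the direct sum question of Kerenidis, Rosén and Urrutia. Four players suffice for a partial function. The method also shows that Raz's parallel repetition theorem does not extend to four players, even for XOR games.

## 1. Results

Kerenidis, Rosén and Urrutia [KRU] introduced public information complexity (PIC) as a multi-party counterpart of two-party information complexity. They asked whether it has the direct sum property, and showed that this would give a direct sum theorem for multi-party communication. We show that neither measure has the property, even approximately.

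Write R for public-coin, number-in-hand communication complexity with error 1/3. Write $f^m$ for the task of computing $f$ on $m$ inputs, with all answers simultaneously correct with probability at least 2/3.

**Theorem 1.** For every sufficiently large $n$ there is a total Boolean function $f_n$ of five inputs, each of $O(n^2)$ bits, such that
$$\mathsf R(f_n)=\Theta(n),\qquad \mathsf{PIC}(f_n)=\Theta(n),$$
whereas for every $m$,
$$\mathsf{PIC}(f_n^m)\le \mathsf R(f_n^m)=O(n+m).$$
The upper bound is achieved by an oblivious protocol, and $f_n$ can be taken to be polynomial-time computable.

Thus $n$ copies cost only a constant times as much as one. The theorem also rules out every replacement for PIC. Any measure that is at most R and has the direct sum property is $O(1)$ on $f_n$, while $\mathsf R(f_n)$ is polynomial in the input length.

**Theorem 2.** For $m\ge2$ and $n\ge C\log m$ there is a partial Boolean function $f$ of four inputs, each of $O(nm\log m)$ bits, with $\mathsf R(f)=\Theta(n)$. Deterministically, $m$ copies of $f$ can be computed with $n+6m$ bits, and their XOR with $n+6$ bits.

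In an *XOR game*, each player receives a question and answers one bit without communicating. The players win if the XOR of their answers equals a prescribed function of the questions. In $G^m$ they must win all of $m$ independent copies.

**Theorem 3.** For every $0<\varepsilon\le1/4$ and $m\ge2$ there is a four-player XOR game $G$, with questions of $O(\log(1/\varepsilon)\log m)$ bits, such that
$$\operatorname{val}(G)\le \tfrac12+\varepsilon,\qquad \operatorname{val}(G^m)\ge\varepsilon^{C}.$$

Throughout, $C$ and $\gamma$ denote positive absolute constants.

### Previous results

The literature is cited from memory. To my knowledge, all three theorems are new.

**Direct sums for two players.** Here the behaviour in Theorem 1 is impossible. Barak, Braverman, Chen and Rao [BBCR] proved that $m$ copies cost at least $\sqrt m$ times one copy, up to logarithmic factors. Amortized communication equals information complexity $I$, and one copy costs at most $2^{O(I)}$ [BR, B].

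Ganor, Kol and Raz [GKR] attained this exponential gap (see also [RS]), but their gap is at most polylogarithmic in the input length. For deterministic protocols and total functions, Mackenzie and Saffidine [MS] obtained a constant-factor saving.

**Direct sums for more players.** Direct sum arguments work when the inputs are independent, or independent after suitable conditioning [BEOPV, RU]. On a blackboard with $k$ players, a saving of order $k/\log k$ is possible [BO]. For a fixed number of players, I know of no earlier randomized counterexample beyond the two-party ones.

**Parallel repetition.** For two players, Raz [R] proved exponential decay at a rate depending only on the value and the answer length. Extending this to more players is a long-standing problem [DHVY]. Verbitsky [V] proved decay for each fixed game. Earlier negative results use growing answer alphabets [FV, HHR] or concern non-signalling strategies [HY].

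Theorem 3 shows that for four players, no bound depending only on the value, the answer length and $m$ can even tend to zero.

**What remains open.** We do not settle the case of three players. We also do not refute exponential decay at a rate depending on the whole game.

### The idea

Our functions are inner products $\langle b,y\rangle$, accompanied by side information. The side information makes the cross terms $\langle b^{(j)},y^{(i)}\rangle$ between different copies free, while each diagonal term remains hard. The single message $\sum_j b^{(j)}$ then serves all copies.

This combines index coding (Birk–Kol) with multiplication of secret-shared values (Ben-Or–Goldwasser–Wigderson). I was led to it by Montgomery's batch inversion trick.

For the lower bounds, the polynomial Freiman–Ruzsa theorem reduces arbitrary strategies to linear maps, which we then exclude by rank arguments. The role of the coefficients in Section 3 is related to work of Gowers–Wolf and Manners on the true complexity of linear systems.

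## 2. Conventions and quoted tools

Players communicate over private channels, and all must output the answer. For a constant number of players, this model and the blackboard model simulate each other within a constant factor. Logarithms are base 2.

Let $X_p$ be player $p$'s input, $\Pi_p$ the messages it receives, and $\mathcal R$ all public and private coins. As shown in [KRU],
$$\mathsf{PIC}_\mu(\pi)=\sum_p H(\Pi_p\mid X_p,\mathcal R),$$
and this is at most the communication cost. The quantity $\mathsf{PIC}(f)$ is the infimum of $\sup_\mu\mathsf{PIC}_\mu(\pi)$ over protocols with error 1/3.

We assume that each player eventually halts, having read the messages sent to it. After deleting unread messages, this covers all oblivious protocols, the setting of the direct sum hypothesis in [KRU].

Call a bit **shared** if it is the XOR of bits that the individual players can compute without communication. Sums of shared bits are shared.

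The **discrepancy** of a Boolean function $g$ under a distribution $\mu$ is
$$\operatorname{disc}_\mu(g)=\max\Big|\mathbb E_{\mu}\,(-1)^{g(X)}\prod_pF_p(X_p)\Big|,$$
where the functions $F_p$ take values in $[-1,1]$. A deterministic $c$-bit blackboard protocol partitions the inputs into at most $2^c$ product sets. This gives the standard bound
$$\mathsf R(g)\ge\Omega\big(\log(1/\operatorname{disc}_\mu(g))\big)-O(1).\tag{1}$$

We write $\operatorname{poly}(\delta)$ for a quantity that is at least $(\delta/2)^C$. For a real function $F$ on $\mathbb F_2^N$, put
$$\|F\|_{U^3}^8=\mathbb E_{w,h_1,h_2,h_3}\prod_{\omega\in\{0,1\}^3}F(w+\omega\cdot h).$$

We use three published theorems. Their constants do not depend on $N$.

* **Balog–Szemerédi–Gowers** [G]. If $A\subseteq\mathbb F_2^N$ has at least $\delta|A|^3$ solutions of $a_1+a_2=a_3+a_4$, then some $A'\subseteq A$ satisfies $|A'|\ge\operatorname{poly}(\delta)|A|$ and $|A'+A'|\le|A'|/\operatorname{poly}(\delta)$.
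* **Polynomial Freiman–Ruzsa** [GGMT]. If $A\subseteq\mathbb F_2^N$ is nonempty and $|A+A|\le K|A|$, then $A$ is covered by at most $2K^{12}$ cosets of a subspace of size at most $|A|$.
* **Polynomial $U^3$ inverse theorem** ([GGMT], building on Samorodnitsky, Green–Tao and Lovett). If $F:\mathbb F_2^N\to[-1,1]$ and $\|F\|_{U^3}\ge\delta$, then $|\mathbb E\,F(-1)^Q|\ge\operatorname{poly}(\delta)$ for some polynomial $Q$ of degree at most two.

## 3. Four players

Let $\mathbb F$ be the field with $2^e$ elements, $e\ge2$, with trace $\operatorname{Tr}z=\sum_{h=0}^{e-1}z^{2^h}$. On $V=\mathbb F^n$ use the nondegenerate $\mathbb F_2$-bilinear form $\langle u,v\rangle=\operatorname{Tr}\sum_s u_sv_s$. It satisfies $\langle\lambda u,v\rangle=\langle u,\lambda v\rangle$. Put
$$Tb=(\operatorname{Tr}b_1,\dots,\operatorname{Tr}b_n)\in\mathbb F_2^n\subseteq V.$$

An *instance of type* $\lambda\in\mathbb F\setminus\{0,1\}$ is a tuple $w=(a,b,x,y)\in V^4$. Player $p$ receives $\pi_p(w)=(u^p,v^p)$:

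| $p$ | $u^p$ | $v^p$ |
|---|---|---|
| 1 | $a$ | $x+y$ |
| 2 | $b$ | $x+\lambda y$ |
| 3 | $a+b$ | $x$ |
| 4 | $a+\lambda b$ | $y$ |

The answer is
$$g(w)=\langle Tb,y\rangle=\sum_s\operatorname{Tr}(b_s)\operatorname{Tr}(y_s).$$
Two types are *conjugate* if one is obtained from the other by repeated squaring.

**Lemma 4.** Consider $m$ instances with publicly known, pairwise non-conjugate types $\lambda_1,\dots,\lambda_m$. Let $\tau=\sum_jTb^{(j)}$. Then $g(w^{(i)})+\langle\tau,y^{(i)}\rangle$ is shared for every $i$.

*Proof.* For $i\ne j$ define an $\mathbb F_2$-linear map, with powers taken coordinatewise:
$$M_{ij}b=\sum_{h=0}^{e-1}\frac{b^{2^h}}{\lambda_i+\lambda_j^{2^h}}.$$
The denominators are nonzero, and $\lambda_iM_{ij}b+M_{ij}(\lambda_jb)=Tb$.

Player $p$ computes $\langle M_{ij}u^p,v^p\rangle$, taking $u^p$ from instance $j$ and $v^p$ from instance $i$. In the sum over the four players, all terms containing $a$ or $x$ cancel. What remains is
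$$\langle M_{ij}b^{(j)},\lambda_iy^{(i)}\rangle+\langle M_{ij}(\lambda_jb^{(j)}),y^{(i)}\rangle=\langle Tb^{(j)},y^{(i)}\rangle.$$
So this bit is shared. Summing over $j\ne i$ proves the lemma. ∎

Consequently, once player 2 sends the $n$ bits of $\tau$ to player 4, all $m$ answers are shared.

**Lemma 5.** For uniform $w$, $\operatorname{disc}(g)\le C2^{-\gamma n}$, regardless of $e$ and $\lambda$.

*Proof.* Write
$$\Lambda(F_1,\dots,F_4)=\mathbb E_w(-1)^{g(w)}\prod_pF_p(\pi_pw),$$
and suppose that $|\Lambda|=\delta>0$.

*Step 1: control by $U^3$.* For $p\ne q$, the map $(\pi_p,\pi_q)$ is a bijection, because $\lambda\ne0,1$. Hence $\pi_p$ maps $\ker\pi_q$ bijectively onto $V^2$.

Fix $p$ and let $\Phi=(-1)^g\,(F_p\circ\pi_p)$. Each other factor $F_q\circ\pi_q$ is invariant under $\ker\pi_q$. One application of Cauchy–Schwarz along each of these three kernels removes the three factors:
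$$|\Lambda|^8\le\mathbb E_{w,h_1,h_2,h_3}\prod_{\omega\in\{0,1\}^3}\Phi(w+\omega\cdot h).$$
Here $h_1,h_2,h_3$ are uniform in the respective kernels. The signs $(-1)^g$ cancel because $g$ is quadratic. The images of $w,h_1,h_2,h_3$ under $\pi_p$ are independent and uniform. Thus, for any $[-1,1]$-valued functions,
$$|\Lambda(F_1,\dots,F_4)|\le\|F_p\|_{U^3}.\tag{2}$$

*Step 2: replacement by quadratic phases.* We use the standard dual-function argument. Let
$$D(z)=\mathbb E\Big[(-1)^{g(w)}\prod_{q\ne1}F_q(\pi_qw)\ \Big|\ \pi_1w=z\Big].$$
Then $\Lambda(D,F_2,F_3,F_4)=\mathbb ED^2\ge\delta^2$, so (2) gives $\|D\|_{U^3}\ge\delta^2$. By the inverse theorem, some quadratic $Q_1$ satisfies
$$|\Lambda((-1)^{Q_1},F_2,F_3,F_4)|=|\mathbb E\,D(-1)^{Q_1}|\ge\operatorname{poly}(\delta).$$
Repeat this for the other three players. We obtain a quadratic $Q=g+\sum_pQ_p\circ\pi_p$ with $|\mathbb E(-1)^Q|\ge\operatorname{poly}(\delta)$.

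Let $r$ be the rank of the bilinear form $Q(w+w')+Q(w)+Q(w')+Q(0)$. Since $|\mathbb E(-1)^Q|^2\le2^{-r}$, we have $r=O(\log(2/\delta))$.

Restrict this form to $w=(a,b,0,0)$ and $w'=(0,0,x,y)$. It becomes $\langle Tb,y\rangle+\sum_p\langle M_pu^p,v^p\rangle$ for some $\mathbb F_2$-linear maps $M_p$. Its four blocks
$$M_1+M_3,\quad M_1+M_4,\quad M_2+M_3,\quad T+\lambda M_2+M_4\lambda$$
each have rank at most $r$. The first three give $\operatorname{rank}(M_2+M_4)\le3r$. Hence
$$\operatorname{rank}_{\mathbb F_2}(T+\lambda M_2+M_2\lambda)\le4r.\tag{3}$$

*Step 3: the rank obstruction.* Every $\mathbb F_2$-linear map $N:V\to V$ has a unique expression $Nb=\sum_{h=0}^{e-1}N^{[h]}b^{2^h}$ with $N^{[h]}\in\mathbb F^{n\times n}$. For a rank-one map $b\mapsto\langle c,b\rangle c'$, we have $N^{[0]}=c'c^{\mathsf T}$. By additivity,
$$\operatorname{rank}_{\mathbb F}N^{[0]}\le\operatorname{rank}_{\mathbb F_2}N.$$
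For the map in (3), $N^{[0]}=I+\lambda M_2^{[0]}+M_2^{[0]}\lambda=I$. Therefore $n\le4r=O(\log(2/\delta))$. ∎

**Proof of Theorem 3.** Choose $e=O(\log m)$ with $\binom m2e/(2^e-2)\le1/2$. The referee chooses $\lambda$ and $w$ uniformly and sends $(\lambda,\pi_pw)$ to player $p$. The answers must XOR to $g(w)$. By Lemma 5, some $n=O(\log(1/\varepsilon))$ makes the value at most $1/2+\varepsilon$.

In $m$ copies, the types are pairwise non-conjugate with probability at least $1/2$. Independently, $\tau=0$ with probability $2^{-n}$. When both events occur, the shares from Lemma 4 win every copy. So $\operatorname{val}(G^m)\ge2^{-n-1}\ge\varepsilon^C$. ∎

**Proof of Theorem 2.** Use the same $e$, and fix pairwise non-conjugate types $\lambda_1,\dots,\lambda_m$. An input of $f$ consists of one instance of each type, with the promise that all have the same answer. The value of $f$ is that answer.

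Given $m$ inputs of $f$, take the instance of type $\lambda_i$ from the $i$th input and apply Lemma 4. After $n$ bits of communication, all answers are shared. Collecting and announcing a shared bit costs six bits. This proves the upper bounds.

For the lower bound, let $\mu_i^\beta$ be the uniform distribution on instances of type $\lambda_i$ with answer $\beta$. Since $\Pr[g=0]=1/2+2^{-n-1}$, Lemma 5 shows that the expectations of any product $\prod_pF_p$ under $\mu_i^0$ and $\mu_i^1$ differ by at most $2C2^{-\gamma n}+2^{1-n}$.

Pass from $\prod_i\mu_i^0$ to $\prod_i\mu_i^1$ one factor at a time. Fixing the other instances preserves the product form of a test, so each step obeys the same bound. Under the equal mixture of these two distributions, $f$ therefore has discrepancy at most $m(C2^{-\gamma n}+2^{-n})$. Now apply (1). ∎

## 4. A total function for five players

The promise in Theorem 2 has no evident cheap test. With a fifth player we can use a linear promise instead, which random parity checks can test. A similar use of a testable promise appears in [DKW].

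### 4.1 Dimension expanders

From now on, $E=\mathbb F_2^n$ carries its usual inner product. We need constants $d$ and $\alpha>0$, and invertible matrices $B_1,\dots,B_d$, such that
$$\dim\Big(K+\sum_jB_jK\Big)\ge(1+\alpha)\dim K\tag{4}$$
for every subspace $K\subseteq E$ of dimension at most $n/2$.

Such matrices exist with $d=4$ and $\alpha=1/10$. For $1\le k\le n/2$, there are at most $2^{1.1nk}$ pairs $K\subseteq K'$ of dimensions $k$ and $\lfloor1.1k\rfloor$. A random invertible matrix maps $K$ into $K'$ with probability at most $2^{-0.45nk}$. So four independent matrices fail (4) with probability at most $\sum_{k\ge1}2^{-0.7nk}<1$.

For an explicit function, use the constant-degree dimension expanders of Bourgain and Yehudayoff [BY], obtained through a reduction of Dvir and Shpilka. To make the matrices invertible, replace each by two invertible matrices that sum to it. This preserves (4). It is possible for $n\ge2$ by a theorem of Zelinsky, and can be done efficiently using rank normal form.

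Extend $B_s$ to all integers $s$ with period $d$.

### 4.2 The function

Put $\ell=dn$. Let $E[i,j]$ be the space of $E$-valued sequences indexed by $\mathbb Z$ that vanish outside $[i,j]$. Choose
$$a\in E[0,\ell+1],\qquad b\in E[0,\ell],\qquad x,y,z\in E[1,\ell].$$
Player $p$ receives two sequences $(u^p,v^p)$:

| $p$ | $u^p_s$ | $v^p_t$ |
|---|---|---|
| 1 | $a_s$ | $x_t+y_t+z_t$ |
| 2 | $b_s$ | $x_t+y_{t+1}+B_t^{\mathsf T}z_t$ for $1\le t\le\ell-1$, and $0$ otherwise |
| 3 | $a_s+b_s$ | $x_t$ |
| 4 | $a_s+b_{s-1}$ | $y_t$ |
| 5 | $a_s+B_sb_s$ | $z_t$ |

Each input has $O(n^2)$ bits. Call a five-tuple of inputs *valid* if it arises in this way. The valid tuples form a linear subspace $\mathcal V$. Define
$$f_n=\begin{cases}\langle b_0,y_1\rangle&\text{on valid inputs},\\0&\text{otherwise}.\end{cases}$$

### 4.3 The protocol

**Lemma 6.** Given $n$ valid inputs, one $n$-bit message makes all $n$ answers shared.

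*Proof.* Take the $u$-sequences from copy $j$ and the $v$-sequences from copy $i$, allowing $i=j$. Put
$$H_{ji}(s,t)=\langle b_s^{(j)},y_{t+1}^{(i)}\rangle.$$
Suppose $s\equiv t\pmod d$, and either $1\le t\le\ell-1$ or $t=\ell<s$. Then
$$\sum_{p=1}^5\langle u_s^p,v_t^p\rangle=H_{ji}(s,t)+H_{ji}(s-1,t-1).\tag{5}$$
Indeed, the terms containing $a_s$ always cancel. If $t\le\ell-1$, the terms containing $x_t$ or $z_t$ also cancel, because $B_s=B_t$. If $t=\ell<s$, then $b_s=0$ and both sides equal $\langle b_{s-1},y_\ell\rangle$.

The left side of (5) is shared. Now let $0\le s,t\le\ell-1$ with $s\equiv t\pmod d$, and telescope (5) along a diagonal.

* If $s<t$, decrease both indices until the first is $-1$. The final term is zero, so $H_{ji}(s,t)$ is shared.
* If $s>t$, increase both indices until the second is $\ell$. The first then exceeds $\ell$, so the last step is permitted and the final term is zero. Again $H_{ji}(s,t)$ is shared.
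* If $s=t$, decrease both indices to $0$. This shows that $H_{ji}(t,t)+H_{ji}(0,0)$ is shared.

Let $t_i=d(i-1)$. Player 2 sends $\tau=\sum_jb^{(j)}_{t_j}$ to player 4, who computes
$$\langle\tau,y^{(i)}_{t_i+1}\rangle=\sum_jH_{ji}(t_j,t_i)$$
for each $i$. By the three cases, this differs from the $i$th answer $H_{ii}(0,0)$ by a shared bit. ∎

The next lemma is a version of amortized equality testing [FKNN].

**Lemma 7.** An oblivious protocol with $O(m)$ bits identifies all invalid inputs among $m$ given inputs, with probability at least $2/3$.

*Proof.* A public random element of $\mathcal V^\perp$ gives a shared test bit. It is zero on a valid input and uniform on an invalid one.

Run rounds $s=1,\dots,\lceil\log 6m\rceil$. In each round, apply a fresh test to every input not yet rejected, and reject those with outcome 1. An invalid input survives all rounds with probability at most $1/(6m)$.

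The outcomes in round $s$ form a vector in $\mathbb F_2^m$, with zeros for inputs already rejected. Its expected weight is at most $m2^{-s}$. Put $w_s=12s^22^{-s}m$. By Markov's inequality, the weight is at most $w_s$ in every round, except with probability $\sum_s1/(12s^2)<1/6$.

Let $h_2$ be the binary entropy function. By the Gilbert–Varshamov argument, some linear map with at most
$$m\,h_2\big(\min\{1/2,\,2w_s/m\}\big)+2$$
output bits is injective on vectors of weight at most $w_s$. Each player sends everyone the image of its share of the outcome vector. All players add these images and decode. The displayed lengths sum to $O(m)$. ∎

To compute $f_n^m$, first apply Lemma 7. Replace the rejected inputs by the all-zero input, which is valid and has answer 0. Then apply Lemma 6 in batches of $n$, padding the last batch, and announce the answers. The protocol is oblivious and costs
$$O(m)+n\lceil m/n\rceil=O(n+m).\tag{6}$$

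## 5. One copy is hard

We use a standard consequence of polynomial Freiman–Ruzsa, and prove the form we need.

**Lemma 8.** Let $X,Y$ be finite $\mathbb F_2$-spaces, let $X_0\subseteq X$, and let $\varphi,\psi,\xi:X\to Y$. Suppose
$$\Pr_{a,b}[\,b\in X_0\text{ and }\varphi(a)+\psi(b)=\xi(a+b)\,]\ge\eta.$$
Then $\psi$ agrees with an affine map on at least $\operatorname{poly}(\eta)|X|$ points of $X_0$.

*Proof.* Let $\Gamma_1$ be the graph of $\varphi$, and $\Gamma$ the graph of $\psi|_{X_0}$. At least $\eta|X|^2$ pairs in $\Gamma_1\times\Gamma$ have their sum in the graph of $\xi$, which has size $|X|$. By Cauchy–Schwarz, at least $\eta^2|X|^3$ pairs of such pairs have equal sums.

The set $\Gamma_1$ has at most $|X|^3$ additive quadruples. A second application of Cauchy–Schwarz therefore gives at least $\eta^4|X|^3$ additive quadruples in $\Gamma$. Also, $|\Gamma|\ge\eta|X|$.

By Balog–Szemerédi–Gowers and polynomial Freiman–Ruzsa, there is a subspace $H\subseteq X\times Y$ with $|H|\le|X|$, one of whose cosets contains $\operatorname{poly}(\eta)|X|$ points of $\Gamma$. These points have distinct first coordinates. Hence $H_0=H\cap(\{0\}\times Y)$ has size at most $1/\operatorname{poly}(\eta)$.

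Write $H=H_0\oplus H_1$. Some coset of $H_1$ still contains $\operatorname{poly}(\eta)|X|$ points of $\Gamma$. Since $H_1$ projects injectively to $X$, this coset lies in the graph of an affine map. ∎

**Proposition 9.** Under the uniform distribution on $\mathcal V$, $\operatorname{disc}(f_n)\le C2^{-\gamma n}$.

*Proof.* Write
$$\mathcal A=E[0,\ell+1],\quad\mathcal B=E[0,\ell],\quad\mathcal Y=E[1,\ell],\quad\mathcal Y'=E[1,\ell-1].$$
Define operators on sequences by $(Sw)_s=w_{s-1}$ and $(Bw)_s=B_sw_s$. Put $J_3=I$, $J_4=S$ and $J_5=B$. Each $J_p$ maps $\mathcal B$ injectively into $\mathcal A$, and $\mathcal Y'$ injectively into $\mathcal Y$.

Let $T_4:\mathcal B\to\mathcal Y$ place $b_0$ in position 1 and zero elsewhere. Let $T_3=T_5=0$.

The variables $a,b,v^3,v^4,v^5$ are independent and uniform. For $p\ge3$ we have $u^p=a+J_pb$. Moreover,
$$f_n=\langle T_4b,v^4\rangle,\qquad v^1=\sum_{p=3}^5v^p,\qquad\langle\psi,v^2\rangle=\sum_{p=3}^5\langle J_p\psi,v^p\rangle\quad(\psi\in\mathcal Y').$$
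Suppose that $F_1,\dots,F_5$ achieve correlation $\delta>0$ with $(-1)^{f_n}$.

**Step 1: a functional equation.** Fix $a,b$ and expand each $F_p(u^p,\cdot)$ in its Fourier series. The correlation conditional on $a,b$ is
$$Z(a,b)=\sum_{\varphi\in\mathcal Y,\ \psi\in\mathcal Y'}\ \prod_{p=1}^5\widehat F_p(u^p;\xi_p),$$
where $\xi_1=\varphi$, $\xi_2=\psi$, and $\xi_p=\varphi+J_p\psi+T_pb$ for $p\ge3$.

For every pair of players $\{p,q\}\ne\{3,5\}$, the map $(\varphi,\psi)\mapsto(\xi_p,\xi_q)$ is injective. This follows from injectivity of the $J_p$, of $I+S$ and of $B+S$. For the last two maps, inspect the last nonzero entry of a sequence.

Any four players can be split into two pairs, neither of which is $\{3,5\}$. Cauchy–Schwarz and Parseval therefore give, for each $q$,
$$\sum_{\varphi,\psi}\prod_{p\ne q}|\widehat F_p(u^p;\xi_p)|\le1.$$
So the terms of $Z(a,b)$ containing a coefficient of magnitude below $\delta/10$ contribute at most $\delta/2$ in total.

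Since $|Z|\le1$ and $\mathbb E|Z|\ge\delta$, we have $|Z(a,b)|>\delta/2$ for at least a $\delta/2$ fraction of pairs $(a,b)$. For each such pair, some term has all five coefficients of magnitude at least $\delta/10$.

For each $p$ and each value of $u^p$, at most $100/\delta^2$ frequencies have coefficients this large. Choose one independently at random, or choose zero if there are none. By averaging, there are functions $\varphi,\psi,\xi_3,\xi_4,\xi_5$ such that
$$\xi_p(a+J_pb)=\varphi(a)+J_p\psi(b)+T_pb\qquad(p=3,4,5)\tag{7}$$
holds on a set $G\subseteq\mathcal A\times\mathcal B$ of density at least $\eta=(\delta/2)(\delta^2/100)^5$.

**Step 2: making $\psi$ affine.** Let
$$\mathcal B_0=\{b:\Pr_a[(a,b)\in G]\ge\eta/2\}.$$
The pairs in $G$ with $b\in\mathcal B_0$ have density at least $\eta/2$. Choose a value of $a_{\ell+1}$ for which this remains true. Then $a$ ranges over a coset of $\mathcal B$, and Lemma 8 applies to (7) with $p=3$.

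We obtain a linear map $M$ and a constant $c$ such that $\psi(b)=Mb+c$ on a set $\mathcal B_1\subseteq\mathcal B_0$ of density $\operatorname{poly}(\delta)$ in $\mathcal B$. Since $\psi$ takes values in $\mathcal Y'$, we may project and assume that $M:\mathcal B\to\mathcal Y'$ and $c\in\mathcal Y'$.

Now let $a$ range over all of $\mathcal A$ again. By the definition of $\mathcal B_0$, the set $G_1=G\cap(\mathcal A\times\mathcal B_1)$ has density $\rho\ge\operatorname{poly}(\delta)$.

**Step 3: two rank bounds.** For $p=3,4,5$, injectivity of $J_p$ lets us choose a linear map $L_p:\mathcal A\to\mathcal Y$ with
$$L_pJ_p=J_pM+T_p\quad\text{on }\mathcal B.$$
Put $\zeta_p(a')=\xi_p(a')+L_pa'+J_pc$. On $G_1$, equation (7) becomes
$$\varphi(a)+L_pa=\zeta_p(a+J_pb).$$

Let $\mathcal A_1=\{a:\Pr_b[(a,b)\in G_1]\ge\rho/2\}$, which has density at least $\rho/2$. For $a\in\mathcal A_1$, the function $\zeta_p$ takes the value $\varphi(a)+L_pa$ on at least a $\rho/2$ fraction of the coset $a+J_p\mathcal B$. So within any one coset of $J_p\mathcal B$, the expression $\varphi(a)+L_pa$ takes at most $2/\rho$ values on $\mathcal A_1$.

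For $p\in\{4,5\}$, let $K_p=J_3\mathcal B\cap J_p\mathcal B$. Choose a coset of $K_p$ in which $\mathcal A_1$ has density at least $\rho/2$. On that part of the coset, $(L_3+L_p)a$ takes at most $4/\rho^2$ values. Some fibre of this linear map thus has density at least $\rho^3/8$ in the coset. Hence
$$\operatorname{rank}\big((L_3+L_p)|_{K_p}\big)\le r:=\log(8/\rho^3)=O(\log(2/\delta)).$$

Substitute $a=Bb$ when $p=5$, and $a=Sb$ with $b\in E[0,\ell-1]$ when $p=4$. We get
$$\operatorname{rank}(MB+BM)\le r,\qquad\operatorname{rank}\big((MS+SM+T_4)|_{E[0,\ell-1]}\big)\le r.\tag{8}$$

**Step 4: a path from $I$ to $0$.** For $1\le t\le\ell-1$, let $M_t$ be the $n\times n$ block of $M$ from position $t$ to position $t$. Set $M_0=I$ and $M_\ell=0$.

For $0\le t<\ell$, the block of the second map in (8) from position $t$ to position $t+1$ is $M_{t+1}+M_t$. At the endpoints, this uses that $M$ has no output in positions $0$ and $\ell$, and that $T_4$ supplies $M_0=I$. Together with the diagonal blocks of the first map in (8), this gives
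$$\operatorname{rank}(M_{t+1}+M_t)\le r\quad(0\le t<\ell),\qquad\operatorname{rank}(M_tB_t+B_tM_t)\le r\quad(0\le t\le\ell).$$
Each $B_j$ occurs within $d$ positions of every $t$. Thus, for all $t$ and $j$,
$$\operatorname{rank}(M_tB_j+B_jM_t)\le(2d+1)r.\tag{9}$$

The rank of $M_t$ goes from $n$ to $0$ in steps of at most $r$. So for some $t$, the kernel $K=\ker M_t$ satisfies
$$n/2-r\le\dim K\le n/2.$$
If $w\in K$ is annihilated by the matrix in (9), then $B_jw\in K$. Therefore $\dim(K+B_jK)\le\dim K+(2d+1)r$ for every $j$. By (4),
$$\alpha(n/2-r)\le d(2d+1)r.$$
Hence $r=\Omega(n)$. Since $r=O(\log(2/\delta))$, the proposition follows. ∎

## 6. Public information complexity

It remains to show that discrepancy bounds PIC. Braverman and Weinstein proved the corresponding statement for two-party information complexity. Our proof uses the coherent profiles of [KRU].

**Lemma 10.** Fix the number $k$ of players. If $\pi$ computes a Boolean function $f$ with error at most $1/3$ under $\mu$, then
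$$\log(1/\operatorname{disc}_\mu(f))=O_k(\mathsf{PIC}_\mu(\pi)+1).$$

*Proof.* Put $I=\mathsf{PIC}_\mu(\pi)$ and $L=2^{9I+1}$. Given player $p$'s input and all coins, list the values of $\Pi_p$ with conditional probability at least $1/L$. Each list has at most $L$ entries. By Markov's inequality, the probability that some actual $\Pi_p$ is unlisted is at most $I/\log L\le1/9$.

A list entry determines the player's entire local run, including its output and the messages in both directions on each of its links. A *profile* is a choice of one entry per player. It is *coherent* if the two ends of every link agree on that link's messages.

Only the actual execution can give a coherent profile. Indeed, by induction along the actual execution, every message sent or read agrees with the coherent profile. Each player therefore also halts at the same point.

Hash link transcripts by a random function to $s=\lceil\log(9L^k)\rceil$ bits. Define
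$$Z(X)=\sum(-1)^{\text{output of player 1}},$$
summing over the profiles whose hashes agree at both ends of every link.

Average over inputs, coins and the hash. The actual profile contributes at least $1/3-1/9$ to $\mathbb E(-1)^fZ$. Incoherent profiles contribute at most $L^k2^{-s}\le1/9$ in absolute value. Hence
$$\mathbb E(-1)^fZ\ge1/9.$$

Now fix the coins and the hash, and group profiles by their hash values $\sigma$ on the $\binom k2$ links. Then
$$Z(X)=\sum_\sigma\prod_pZ_{p,\sigma}(X_p).$$
Here $Z_{p,\sigma}$ counts player $p$'s entries consistent with $\sigma$, with signs when $p=1$. Since $|Z_{p,\sigma}|\le L$,
$$1/9\le2^{s\binom k2}L^k\operatorname{disc}_\mu(f).$$
Taking logarithms proves the lemma. ∎

**Proof of Theorem 1.** The upper bounds, including those for one copy, follow from (6). Proposition 9 and (1) give $\mathsf R(f_n)=\Omega(n)$. Proposition 9 and Lemma 10 give $\mathsf{PIC}(f_n)=\Omega(n)$. Both lower bounds hold already for average error under the uniform distribution on $\mathcal V$. With the explicit matrices of Section 4.1, $f_n$ is computable in polynomial time. ∎
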